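\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{A Nearly Linear Time Crossover for LP Rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-order methods solve large linear programs (LPs) approximately in nearly
linear time, but they do not return vertices. Iterated rounding and many other
uses of an LP need a vertex, and the crossover methods that supply one solve
linear systems. We show that crossover can be done with matrix-vector products
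alone. Given any feasible point of any LP, $\tO(1/\eps)$ products give an exact
vertex of the LP with an $\eps$-perturbed right-hand side. The expectation of
the output is the input, and the running time does not depend on any condition
number. In particular, a Carath\'eodory reduction to linearly independent
columns, with small componentwise error, takes nearly linear time. The
dependence on $\eps$ is optimal among local algorithms, up to logarithmic
factors. As consequences, we compute near-optimal basic solutions of
box-constrained and packing LPs of size $N$ in $\tO(N/\eps)$ time, and we carry
out iterated rounding of column-sparse systems in nearly linear work and
polylogarithmic depth.
\end{abstract}

\section{Introduction}

LP rounding relaxes a combinatorial problem to a linear program, solves the
relaxation, and converts the solution to an integral one. Sridhar et
al.~\cite{SBL} showed that a cheap approximate solver can be used in the middle
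step when the rounding scheme is \emph{oblivious}, meaning that it accepts any
feasible fractional point. Approximate solvers have improved greatly since
then. Broad classes of LPs of size $N$ can be solved to accuracy $\eps$ in
$\tO(N/\eps)$ time~\cite{AO,She}, and first-order codes are in routine
use~\cite{PDLP}.

Many rounding arguments, however, start from a \emph{vertex}. They use the fact
that the columns of the fractional variables are linearly
independent~\cite{KLR,LST,LRS}. A first-order method typically returns a dense
average of iterates, which has no such structure. The passage from a feasible
point to a vertex is called \emph{crossover} or \emph{purification}. Its
textbook form computes a null vector of the fractional columns, moves along it
until one variable reaches a bound, and repeats. For a general sparse matrix,
no nearly linear time algorithm is known for even one of these steps, and there
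may be linearly many of them.

This paper shows that, at a given accuracy, a vertex costs about as much as a
first-order solve. We make three contributions. First, we give a crossover
algorithm that uses $\tO(1/\eps)$ matrix-vector products on an arbitrary matrix
(Theorem~\ref{th:main}). It never computes a null vector or a rank, yet with
high probability the fractional columns of its output are exactly independent.
Second, we show that the algorithm is local and that every local algorithm
needs $\Omega(1/\eps)$ rounds (Theorem~\ref{th:lower}). Third, we derive
nearly linear time algorithms for near-optimal basic solutions and for iterated
rounding (Section~\ref{sec:apps}).

The price is a perturbation of the right-hand side, of the kind that an
approximate solver already makes. We explain in Section~\ref{sec:approx} why
removing it would require a nearly linear time solver for all sparse linear
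systems.

\paragraph*{Related Work.}
Classical purification takes $O(m^2n)$ operations on an $m\times n$ matrix.
Megiddo~\cite{Meg} gave the strongly polynomial primal-dual crossover on which
modern solvers are based, and Beling and Megiddo~\cite{BM} accelerated
purification by fast matrix multiplication. Maalouf et al.~\cite{MJF} perform
Carath\'eodory reduction in $O(mn)+\mathrm{poly}(m)\log n$ time. One can also
optimize a random objective to high accuracy, at roughly the cost of matrix
multiplication~\cite{CLS}. Recent practical methods use random cost
perturbations~\cite{GWXY,LL}. The closest to ours in aim is that of Liu and
Lu~\cite{LL}, which avoids simplex pivots but calls LP and least-squares
solvers. Approximate Carath\'eodory theorems~\cite{MPVW} and fast partial
coloring~\cite{JSS,JRT} reduce the number of fractional variables, but do not
give linear independence. To our knowledge, no subquadratic algorithm for our
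task was known on general sparse matrices, even for constant $\eps$.

We build on several earlier ideas. The potential in Lemma~\ref{lem:track} is
an unnormalized form of the conjugate of Sherman's area-convex
regularizer~\cite{She}; see also~\cite{CST,JT}. Freezing coordinates at the
boundary of a cube, and taking a union bound over the frozen sets, come from
discrepancy theory~\cite{LM,Rot}. Moving in a symmetric box and then choosing a
sign is used in sparsification~\cite{RR}. Unbiased purification appears in the
cube method~\cite{DT}. Our proof that bad starting points form a thin set is
modeled on the analysis of saddle point escape by Jin et al.~\cite{Jin}. The
new step is to combine an expanding map with a correction that cannot observe
the null space. This removes half of the null space at once, without locating
it.

\section{Background: Rounding from Basic Solutions}

\paragraph*{Preliminaries.}
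We consider LPs of the form
\begin{equation}\label{eq:LP}
\min\ c^Tx \quad\text{s.t.}\quad Ax=b,\quad 0\le x\le u,
\end{equation}
where $A\in\R^{m\times n}$ and $u_j\in(0,\infty]$. Inequalities are written
with slack variables. Let $N$ be $m+n$ plus the number of nonzeros of $A$.
Absolute values, squares, exponentials, logarithms and inequalities of vectors
and matrices are taken entrywise. The notation $\tO$ hides factors polynomial
in
\[
\Lambda:=\ln\frac{2mn}{\eps\delta},
\]
where $\eps\in(0,1/2]$ is the accuracy and $\delta\in(0,1/2]$ is the failure
probability. We count real arithmetic operations in the main text, and treat
finite precision in Appendix~\ref{app:bits}.

\begin{definition}
The \emph{free set} of a point $0\le y\le u$ is $F(y)=\{j:0<y_j<u_j\}$. The
point $y$ is \emph{basic} if the columns of $A$ indexed by $F(y)$ are linearly
independent. Equivalently, $y$ is a vertex of the feasible region of
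\eqref{eq:LP} with right-hand side $Ay$.
\end{definition}

\paragraph*{Example: Scheduling on Unrelated Machines.}
Job $j$ takes time $p_{ij}$ on machine $i$. To test a makespan $\tau$, discard
the pairs with $p_{ij}>\tau$ and consider
\[
\sum_i x_{ij}=1\ \text{ for each job } j,\qquad
\sum_j p_{ij}x_{ij}\le\tau\ \text{ for each machine } i,\qquad x\ge0.
\]
A feasible point may split every job among all machines. At a basic point,
linear independence and Hall's theorem allow the split jobs to be matched to
distinct machines, which gives makespan $2\tau$~\cite{LST}. The counting does
not use the values on the right-hand side. A basic point for a slightly
different right-hand side therefore gives almost the same guarantee.

\section{Main results}

We first state the crossover theorem. We then describe its two subroutines,
one that keeps the residual small and one that drives coordinates to their
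bounds, and combine them. The lemmas are proved in the supplementary material.

\subsection{Approximating Basic Solutions}\label{sec:approx}

\begin{theorem}\label{th:main}
Let $A$ be any real matrix and let $0\le x\le u$. Algorithm~\ref{alg:cross}
returns a random point $0\le y\le u$ with the following properties.
\begin{enumerate}
\item[(i)] With probability at least $1-\delta$, the point $y$ is basic.
\item[(ii)] $\E y=x$, and $y_j=x_j$ for all $j\notin F(x)$.
\item[(iii)] There is a random point $0\le z\le u$ with $\E z=x$ such that, in
every run,
\[
|A(y-x)|\le\eps\,|A|z\qquad\text{and}\qquad|A(z-x)|\le\eps\,|A|z .
\]
In particular, $\E\,|A(y-x)|\le\eps\,|A|x$.
\end{enumerate}
The algorithm uses $O(\Lambda^6/\eps)$ products with $A$, $|A|$ and their
transposes, and a comparable number of entrywise vector operations. It takes
$\tO(N/\eps)$ work and $\tO(1/\eps)$ parallel depth.
\end{theorem}

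In the common settings the auxiliary point $z$ can be eliminated.

\begin{corollary}\label{co:main}
The following bounds hold in every run.
\begin{enumerate}
\item[(a)] If $u=\one$ and each row of $A$ has $\ell_1$ norm at most $1$, then
$\|A(y-x)\|_\infty\le\eps$.
\item[(b)] If $A\ge0$, then $(1-2\eps)Ax\le Ay\le(1+2\eps)Ax$.
\item[(c)] If the entries of $A$ lie in $[-1,1]$, one row of $A$ is $\one^T$,
and $\one^Tx=1$, then $\|A(y-x)\|_\infty\le2\eps$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (a), $|A|z\le\one$. For any nonnegative row $a^T$ of $A$, the second
inequality in (iii) gives $a^Tz\le a^Tx/(1-\eps)\le2a^Tx$. This proves (b). In
case (c) it gives $\one^Tz\le2$, and so $|A|z\le2\cdot\one$.
\end{proof}

With no upper bounds, cases (b) and (c) are algorithmic forms of
Carath\'eodory's theorem. The support has size at most
$\operatorname{rank}(A)$, with no extra factor depending on $\eps$.

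Optimality is also preserved. Suppose that $x$ is optimal for \eqref{eq:LP}. By
(ii), any dual solution complementary to $x$ is complementary to $y$. Hence $y$
is optimal for the right-hand side $Ay$.

To see why we allow a perturbation, let $B$ be a nonsingular $n\times n$ matrix
and scale $f$ so that $\|B^{-1}f\|_\infty<1$. The polytope
$\{(w,t)\in[-1,1]^{n+1}:Bw=tf\}$ contains the origin, and its only vertices are
$\pm(B^{-1}f,1)$. Exact crossover therefore solves arbitrary linear systems.
We do not claim that $y$ is close to a vertex of the unperturbed LP, or that
its free columns are well conditioned.

\subsection{Tracking the Residual}

In this subsection and the next, $M$ is a matrix with $m$ rows and $n'\le n$
columns, and each row has $\ell_1$ norm at most $1$. We write $M_S$ for $M$
with the columns outside $S$ set to zero.

Consider the following online problem. A vector $g\in[-1,1]^{n'}$ is fixed and
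hidden. In step $t=1,\dots,T$, a \emph{tracker} receives a column set $S_t$ and
the vector $f_t=M_{S_t}g$. It answers with a vector $w_t\in[-1,1]^{n'}$. The
set $S_t$ may depend on the earlier answers.

\begin{lemma}\label{lem:track}
There is a deterministic tracker, whose answers depend only on $M$, $T$ and the
pairs $(S_t,f_t)$ received so far, such that
\[
\Big\|\sum_{t=1}^T\big(f_t-M_{S_t}w_t\big)\Big\|_\infty\le9\ln(8m).
\]
Each step uses $O(\log 2T)$ products with $M$, $|M|$ and their transposes.
\end{lemma}

Two features matter. The bound does not grow with $T$ or with the number of
changes in $S_t$. Also, the tracker learns about $g$ only through the products
$M_{S_t}g$.

\subsection{Reaching a Vertex: Repeated Doubling}

Algorithm~\ref{alg:expand} starts at a small random point of the cube and tries
to double it $R$ times. Each doubling is split into $T$ short steps, and the
tracker corrects each step. A coordinate that reaches the boundary stops moving
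for the rest of the run.

\begin{algorithm}[h]
\caption{$\mathrm{Expand}(M,\eta)$}\label{alg:expand}
\begin{algorithmic}[1]
\STATE $R\leftarrow\lceil\log_2(48n^2/\eta)\rceil$;\quad
$T\leftarrow\lceil20R\ln(8m)/\eta\rceil$;\quad $S\leftarrow\{1,\dots,n'\}$
\STATE Draw $v$ uniformly from $[-\eta/2,\eta/2]^{n'}$
\FOR{stage $s=1,\dots,R$}
\STATE Set $g_j\leftarrow v_j$ for $j\in S$ and $g_j\leftarrow0$ otherwise;
start a new tracker
\FOR{$t=1,\dots,T$}
\STATE Send $(S,M_Sg)$ to the tracker and receive $w$
\STATE $v_j\leftarrow v_j+(g_j-w_j)/T$ for all $j\in S$
\STATE Remove from $S$ every $j$ with $|v_j|\ge1$
\ENDFOR
\ENDFOR
\STATE Return the projection $d$ of $v$ onto $[-1,1]^{n'}$
\end{algorithmic}
\end{algorithm}

The \emph{nullity} of a set of columns is their number minus their rank.

\begin{lemma}\label{lem:expand}
Let $\eta\in(0,1]$. The output $d$ of Algorithm~\ref{alg:expand} always
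satisfies $\|Md\|_\infty\le\eta$. If the columns of $M$ have nullity $k\ge1$,
then with probability at least $1-e/6>1/2$ the columns indexed by
$\{j:|d_j|<1\}$ have nullity less than $k/2$.
\end{lemma}

The idea is as follows. Let $h$ be a null vector supported on coordinates that
never stop. Adding $h$ to the starting point does not change what the tracker
sees, so it adds $2^Rh$ to the final point. Since these coordinates stay inside
the cube, $h$ must be tiny. Thus a subspace of null vectors can survive only
from a set of starting points that is thin in every direction of that subspace.
There are too few candidate subspaces for these thin sets to cover half of the
starting points.

Algorithm~\ref{alg:cross} applies this procedure in the largest box that is
centered at the current point and respects the bounds. A coordinate with
$|d_j|=1$ reaches one of its true bounds under at least one of the moves
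$\pm d$, so we choose the sign at random.

\begin{algorithm}[h]
\caption{Crossover for \eqref{eq:LP}}\label{alg:cross}
\begin{algorithmic}[1]
\STATE $P\leftarrow\lceil16\ln(n/\delta)\rceil$;\quad
$\eta\leftarrow\eps/P$;\quad $y\leftarrow x$
\FOR{phase $1,\dots,P$}
\STATE $D_j\leftarrow\min(y_j,u_j-y_j)$ for all $j$
\STATE Form $M$ on the columns $F(y)$ by $M_{ij}=A_{ij}D_j/(|A|D)_i$, where
$0/0=0$
\STATE $d\leftarrow\mathrm{Expand}(M,\eta)$; draw $\sigma\in\{-1,1\}$ uniformly
and independently
\STATE $y_j\leftarrow y_j+\sigma D_jd_j$ for all $j\in F(y)$
\ENDFOR
\STATE Return $y$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:phase}
Let $k(y)$ be the nullity of the columns of $A$ indexed by $F(y)$. Suppose that
one phase takes $y$ to $y'$. Then $0\le y'\le u$, and
\[
|A(y'-y)|\le\eta\,|A|y,\qquad \E[y'\mid y]=y,\qquad
\E[k(y')\mid y]\le\tfrac{15}{16}\,k(y).
\]
\end{lemma}

\paragraph*{Worst-Case Complexity Bounds.}
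We now prove Theorem~\ref{th:main}. Let $y^0=x,y^1,\dots,y^P=y$ be the iterates
of Algorithm~\ref{alg:cross}. Lemma~\ref{lem:phase} gives
$\E k(y)\le ne^{-P/16}\le\delta$. Since $k(y)$ is a nonnegative integer, (i)
follows. The iterates form a martingale and only free coordinates move, which
gives (ii).

Put $z=\frac1P\sum_{s<P}y^s$. Then $0\le z\le u$ and $\E z=x$. Summing the
errors of the phases gives
\[
|A(y^s-x)|\le\eta\sum_{s'<P}|A|y^{s'}=\eps\,|A|z\qquad\text{for every }s\le P.
\]
Taking $s=P$ gives the first inequality in (iii), and averaging over $s<P$
gives the second.

Finally, $P$, $R$ and $\log T$ are $O(\Lambda)$, and $T=O(\Lambda^3/\eps)$. The
number of products is $O(PRT\log T)=O(\Lambda^6/\eps)$. Each takes $O(N)$ work
and $O(\log N)$ depth. \qed

\subsection{Enhancements}

\paragraph*{Local Implementation.}
Place a processor on every row and every column of $A$, and join row $i$ to
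column $j$ when $A_{ij}\ne0$. Each processor knows its own entries, the
parameters $m,n,\eps,\delta$ and a shared random string. Column $j$ also knows
$x_j$ and $u_j$, and must output $y_j$. In each round, neighbors exchange
messages. We call an algorithm in this model \emph{local}.

Algorithm~\ref{alg:cross} and its tracker use only matrix-vector products and
entrywise operations. They therefore run in $\tO(1/\eps)$ rounds, although
linear independence is a global property. This number of rounds is nearly
optimal.

\begin{theorem}\label{th:lower}
Let $\eps\le1/16$. Consider instances with $u=\one$ in which each row has at
most two nonzeros, both in $[-1,1]$. A local algorithm that, on each such
instance, finds a basic $y$ with $\|A(y-x)\|_\infty\le\eps$ with probability
greater than $1/2$ needs at least $2\lfloor1/(16\eps)\rfloor$ rounds.
\end{theorem}

\paragraph*{Finite Precision.}
Exact independence does not require exact real arithmetic. If the input
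consists of dyadic rationals with $\beta$ bits, then Theorem~\ref{th:main}
holds for a variant that uses numbers with $O(\beta+\Lambda^3)$ bits. The
details are in Appendix~\ref{app:bits}.

\section{Applications}\label{sec:apps}

We consider two questions: whether approximate LP solvers can be made to return
basic solutions, and whether those solutions suffice for iterated rounding. The
proofs are in Appendix~\ref{app:apps}.

\subsection{Can a First-Order Solver Return a Basic Solution?}

It can, at the cost of logarithmic factors. Because crossover is unbiased, the
objective value can be controlled without adding it as a constraint.

\begin{theorem}\label{th:solve}
Each of the following can be computed in $\tO(N/\eps)$ time, with probability
at least $1-\delta$.
\begin{enumerate}
\item[(a)] Suppose that \eqref{eq:LP} is feasible, that $u=\one$, and that $c$
and the rows of $A$ are scaled to have $\ell_1$ norm at most $1$. We obtain a
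basic $y$ with $\|Ay-b\|_\infty\le\eps$ and $c^Ty\le\OPT+\eps$.
\item[(b)] Consider a bounded packing LP $\max\{c^Tx:Ax\le\one,\ x\ge0\}$ with
$A,c\ge0$. We obtain a feasible $y$ with $c^Ty\ge(1-\eps)\OPT$ that is a vertex
of $\{x\ge0:Ax\le b'\}$ for some $(1-\eps)\one\le b'\le\one$.
\end{enumerate}
\end{theorem}

\subsection{Can Iterated Rounding Run in Nearly Linear Time?}

The next result is a fast form of the rounding theorem of Karp et
al.~\cite{KLR} for nonnegative matrices. The rule for dropping constraints is
the classical one, and Algorithm~\ref{alg:cross} replaces the linear algebra.

\begin{theorem}\label{th:round}
Let $A\ge0$ have column sums at most $\Delta$. Partition the variables into
blocks, and let $x\ge0$ sum to $1$ on each block. In $\tO(N/\eps^3)$ work and
$\tO(1/\eps^3)$ depth we can sample $X\in\{0,1\}^n$, with exactly one $1$ in
each block, such that $\E X\le(1+\eps)x$ and, with probability at least
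$1-\delta$,
\[
AX\le(1+\eps)(Ax+\Delta\one).
\]
\end{theorem}

In \emph{$d$-dimensional vector scheduling}, job $j$ uses $p_{ij\ell}\ge0$
units of resource $\ell\in\{1,\dots,d\}$ when it is placed on machine $i$. The
goal is to minimize the largest load of any resource on any machine.

\begin{corollary}\label{co:vec}
A $(1+\eps)(d+1)$-approximate schedule for an instance of size $N$ can be found
with probability at least $1-\delta$ in $\tO(N/\eps^3)$ work and
$\tO(1/\eps^3)$ depth.
\end{corollary}

Up to the factor $1+\eps$, this is the ratio obtained by rounding exact
vertices. For $d=1$, a nearly linear time algorithm was given by Li~\cite{Li}.

\section{Conclusion}

Any feasible point of any LP can be converted, without bias, into a basic
solution for a nearby right-hand side using $\tO(1/\eps)$ matrix-vector
products. Approximate solvers can therefore be used with rounding arguments
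that rely on linear independence and tolerate a small change in the right-hand
side. We have not optimized the logarithmic factors or tested the method
numerically. It remains open whether the free columns can also be made well
conditioned within the same time.

\newpage
\appendix
\begin{center}{\bf\large Supplementary Material}\end{center}

\section{Tracking Results}\label{app:track}

We construct the tracker and prove Lemma~\ref{lem:track}. Let $\bar M$ consist
of the $2m$ rows of $M$ and $-M$. Put $\bar f=(f,-f)$ and $B=|\bar M|$. It
suffices to bound every entry of $\sum_t(\bar f_t-\bar M_{S_t}w_t)$ from above.

\paragraph*{The Tracker.}
The state consists of $r\in\R^{2m}$ and $p\in\R^{n'}$, both initially zero. On
receiving $(S,f)$, define for $w\in[-1,1]^{n'}$ and positive $q\in\R^{2m}$
\[
Q(w)=\exp\Big(r+\tfrac18(\bar f-\bar M_Sw)-\tfrac1{16}Bw^2\Big),\qquad
W(q)_j=\Pi_{[-1,1]}\Big(\frac{8p_j+(\bar M_S^Tq)_j}{(B^Tq)_j}\Big).
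\]
Here $\Pi$ denotes projection. For a zero column of $M$ we set $W(q)_j=0$; such
a coordinate has $p_j=0$ throughout and plays no role below.

Let $L=\lceil\log_2T\rceil$. Starting from $w^0=0$, compute
$w^{l+1}=W(Q(w^l))$ for $l=0,\dots,L$. Put $q=Q(w^L)$, answer
$w=w^{L+1}=W(q)$, and pass to the state
\begin{equation}\label{eq:state}
r^+=\ln q+\tfrac1{16}Bw^2,\qquad p^+=p+\tfrac18\bar M_S^Tq .
\end{equation}
This uses $O(\log 2T)$ products and has no access to $g$.

\paragraph*{The Inner Iteration Contracts.}
The rows of $B$ sum to at most $1$, so on the cube
\begin{equation}\label{eq:lipQ}
\|\ln Q(w)-\ln Q(w')\|_\infty
\le\Big(\frac18+\frac2{16}\Big)\|w-w'\|_\infty=\frac14\|w-w'\|_\infty .
\end{equation}
Let $\omega_j$ be the ratio inside the projection that defines $W(q)_j$. Then
\[
\frac{\partial\omega_j}{\partial\ln q_i}
=\frac{q_i\big((\bar M_S)_{ij}-\omega_jB_{ij}\big)}{(B^Tq)_j},
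\qquad\text{so}\qquad
\sum_i\Big|\frac{\partial\omega_j}{\partial\ln q_i}\Big|\le1+|\omega_j| .
\]
The projection is locally constant where $|\omega_j|>1$. Hence $W$ is
$2$-Lipschitz in the maximum norm as a function of $\ln q$. Together with
\eqref{eq:lipQ}, this shows that $W\circ Q$ contracts by a factor $1/2$.
Therefore $\|w^{L+1}-w^L\|_\infty\le2^{-L}\le1/T$. With
$\theta=\ln q-\ln Q(w)$, equations \eqref{eq:state} and \eqref{eq:lipQ} give
\begin{equation}\label{eq:rstep}
r^+=r+\tfrac18(\bar f-\bar M_Sw)+\theta,\qquad
\|\theta\|_\infty\le\frac1{4T}.
\end{equation}

\paragraph*{The Potential.}
Define
\[
G(r,p,a)=p^Ta+\sum_{i=1}^{2m}\exp\Big(r_i-\tfrac1{16}(Ba^2)_i\Big),\qquad
\Phi(r,p)=\max_{a\in[-1,1]^{n'}}G(r,p,a).
\]
The function $G$ is convex in $(r,p)$. It is also concave in $a$ on the cube.
Indeed, the second derivative of its $i$th exponential in a direction $h$ is a
positive multiple of
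\[
\frac1{64}\Big(\sum_jB_{ij}a_jh_j\Big)^2-\frac18\sum_jB_{ij}h_j^2 ,
\]
and this is nonpositive by Cauchy--Schwarz, since $\sum_jB_{ij}a_j^2\le1$.

At the point $(r^+,p^+,w)$ the $i$th exponential equals $q_i$. The derivative
of $G$ in $a_j$ at this point is therefore $p_j^+-\frac18w_j(B^Tq)_j$. By
construction, $w_j=\Pi_{[-1,1]}\big(8p_j^+/(B^Tq)_j\big)$. So $w$ satisfies the
first-order conditions for a maximum over the cube, and by concavity
$\Phi(r^+,p^+)=G(r^+,p^+,w)$.

The gradient of $G$ in $(r,p)$ at the same point is $(q,w)$. Convexity,
\eqref{eq:state} and \eqref{eq:rstep} give
\begin{align*}
\Phi(r^+,p^+)&\le G(r,p,w)+q^T(r^+-r)+w^T(p^+-p)\\
&\le\Phi(r,p)+\tfrac18q^T\bar f+q^T\theta ,
\end{align*}
because the two terms $\mp\frac18q^T\bar M_Sw$ cancel. Since
$\bar f=\bar M_Sg$, we have $\frac18q^T\bar f=g^T(p^+-p)$. The function
$\Psi(r,p)=\Phi(r,p)-g^Tp$ thus satisfies
\[
\Psi(r^+,p^+)\le\Psi(r,p)+q^T\theta .
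\]

Choosing $a=g$ in the definition of $\Phi$ shows that, in every state,
\[
\Psi(r,p)\ge e^{-1/16}\sum_ie^{r_i}\ge\frac12\sum_ie^{r_i}.
\]
As $q\le e^{r^+}$, it follows that $q^T\theta\le\Psi(r^+,p^+)/(2T)$. Hence
$\Psi$ grows by a factor of at most $(1-\frac1{2T})^{-1}$ in one step, and by
at most $2$ in $T$ steps. Its initial value is $2m$, so $r_i\le\ln(8m)$
throughout. Summing \eqref{eq:rstep} over the steps gives
\[
\sum_{t=1}^T(\bar f_t-\bar M_{S_t}w_t)_i\le8\ln(8m)+2\le9\ln(8m),
\]
which proves Lemma~\ref{lem:track}. \qed

\section{Details of the Crossover Algorithm}\label{app:cross}

\subsection{Proof of Lemma~\ref{lem:expand}}

\paragraph*{The Residual.}
At the start of every step, $|v_j|<1$ for all $j\in S$. Thus $g$ lies in the
cube, and Lemma~\ref{lem:track} applies in each stage. One step changes $Mv$ by
$(M_Sg-M_Sw)/T$, so one stage changes it by at most $9\ln(8m)/T$ in the maximum
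norm. A step moves each coordinate by at most $2/T$, so at the end
$\|d-v\|_\infty\le2/T$. Initially $\|Mv\|_\infty\le\eta/2$. Therefore
\[
\|Md\|_\infty\le\frac\eta2+\frac{9R\ln(8m)+2}{T}
\le\frac\eta2+\frac{10R\ln(8m)}T\le\eta .
\]

\paragraph*{Comparing Two Runs.}
A run is determined by its starting point in $C=[-\eta/2,\eta/2]^{n'}$. Fix a
subspace $K\subseteq\ker M$. Let $E_K\subseteq C$ be the set of starting points
for which the final set $S$ contains the support of every vector in $K$. This
is a Borel set. We claim that
\begin{equation}\label{eq:thin}
a\in E_K,\quad a+h\in E_K,\quad h\in K
\qquad\Longrightarrow\qquad\|h\|_\infty<2^{1-R}.
\end{equation}

Let $v$ and $v'$ denote the iterates started from $a$ and $a+h$. We show by
induction that the two runs have the same sets $S$ and the same tracker states,
and that after $t$ steps of stage $s$,
\begin{equation}\label{eq:diff}
v'-v=2^{s-1}(1+t/T)\,h .
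\end{equation}
This holds at the start. The sets $S$ only shrink, so in both runs
$\supp h\subseteq S$ at all times. At the start of stage $s$ we therefore have
$g'=g+2^{s-1}h$. In each step of that stage,
\[
M_Sg'=M_Sg+2^{s-1}Mh=M_Sg .
\]
The two trackers receive the same input and give the same answer. The
difference $v'-v$ increases by $2^{s-1}h/T$, which preserves \eqref{eq:diff}.
Coordinates outside $\supp h$ have equal values in the two runs, so they are
removed at the same time. Coordinates in $\supp h$ are removed in neither run.
This completes the induction.

At the end $v'-v=2^Rh$, while $|v_j|<1$ and $|v'_j|<1$ for all $j\in\supp h$.
This proves \eqref{eq:thin}.

\paragraph*{The Probability That a Fixed Subspace Survives.}
Let $\kappa=\dim K\ge1$, and consider the ball
$U=\{h\in K:\|h\|_\infty\le\eta/(2n)\}$. Choose a maximal set $H\subseteq U$
whose points have pairwise distances at least $2^{1-R}$ in the maximum norm.
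The balls of radius $2^{1-R}$ around the points of $H$ cover $U$. Comparing
$\kappa$-dimensional volumes in $K$ gives
\[
|H|\ge\Big(\frac{\eta\,2^R}{4n}\Big)^\kappa\ge(12n)^\kappa .
\]
By \eqref{eq:thin}, the translates $E_K+h$ with $h\in H$ are pairwise disjoint.
They all lie in $(1+1/n)C$, whose volume is at most $e$ times that of $C$.
Hence a uniform starting point lies in $E_K$ with probability at most
\begin{equation}\label{eq:prob}
e\,(12n)^{-\kappa}.
\end{equation}

\paragraph*{Counting the Subspaces.}
The final set $S$ equals $\{j:|d_j|<1\}$. The nullity of these columns is the
dimension of
\[
K^*=\{h\in\ker M:h_j=0\text{ for all }j\notin S\}.
\]
The starting point of the run lies in $E_{K^*}$. Suppose that $\dim K^*\ge k/2$.
Then $K^*$ has codimension at most $k/2$ in $\ker M$, so it is cut out of
$\ker M$ by at most $\lfloor k/2\rfloor$ of the equations $h_j=0$.

Put $\kappa_0=\lceil k/2\rceil\ge1$. We have shown that $K^*$ belongs to a
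list, depending only on $M$, of at most
$(n+1)^{\lfloor k/2\rfloor}\le(2n)^{\kappa_0}$ subspaces, each of dimension at
least $\kappa_0$. By \eqref{eq:prob} and a union bound,
\[
\Pr[\dim K^*\ge k/2]\le(2n)^{\kappa_0}\cdot e\,(12n)^{-\kappa_0}
=e\,6^{-\kappa_0}\le e/6 .
\]
This proves Lemma~\ref{lem:expand}. \qed

\subsection{Proof of Lemma~\ref{lem:phase}}

Since $|d_j|\le1$, the choice of $D$ gives $0\le y'\le u$. The independent
random sign gives $\E[y'\mid y]=y$. By Lemma~\ref{lem:expand} and $D\le y$,
\[
|A(y'-y)|_i=(|A|D)_i\,|Md|_i\le\eta\,(|A|y)_i .
\]

Write $F=F(y)$ and $k=k(y)$. Since $F(y')\subseteq F$, we always have
$k(y')\le k$, and we may assume $k\ge1$. A row with $(|A|D)_i=0$ vanishes on
$F$. Apart from such rows, $M$ arises from the columns $F$ of $A$ by positive
row and column scalings. So each subset of $F$ has the same nullity in $M$ as
in $A$.

For $J\subseteq F$, let $\rho(J)$ be the dimension of the span of the
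functionals $h\mapsto h_j$, $j\in J$, restricted to $\ker M$. The function
$\rho$ is subadditive, and the columns $F\setminus J$ have nullity $k-\rho(J)$.

Take $J=\{j:|d_j|=1\}$. With probability at least $1/2$,
Lemma~\ref{lem:expand} gives $\rho(J)>k/2$. For $\sigma=\pm1$ let
\[
J_\sigma=\{j\in J:y_j+\sigma D_jd_j\in\{0,u_j\}\}.
\]
One of the values $y_j\pm D_j$ is a bound of variable $j$, so
$J=J_1\cup J_{-1}$. If $\rho(J)>k/2$, then $\rho(J_\sigma)>k/4$ for at least
one of the two signs. Thus $k(y')\le3k/4$ with probability at least $1/4$, and
$\E[k(y')\mid y]\le\frac{15}{16}k$. \qed

\section{The Lower Bound for Local Algorithms}

We prove Theorem~\ref{th:lower}. Let $k=\lfloor1/(16\eps)\rfloor\ge1$ and
$\sigma\in\{-1,1\}$. The matrix $A$ has columns $0,\dots,2k+1$ and rows
$0,\dots,2k$, given by
\[
(Av)_0=v_1-\tfrac12v_0,\qquad (Av)_k=v_{k+1}-\sigma v_k,\qquad
(Av)_i=v_{i+1}-v_i\quad(i\ne0,k).
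\]
Take $x=\frac12\one$. Suppose that $y$ is a correct output, and put
$v=2y-\one$. Then $\|Av\|_\infty\le2\eps$. Summing along the path shows that
$v_j$ is within $2\eps(2k+1)\le3/8$ of $v_0/2$ for $1\le j\le k$, and within
$3/8$ of $\sigma v_0/2$ for $j>k$. So all columns $j\ge1$ are free.

There are more columns than rows and $y$ is basic, so column $0$ is not free.
Hence $|v_0|=1$, and the product $v_0v_{2k+1}$ has sign $\sigma$.

Initially only row $k$ and column $k$ know $\sigma$. Both are at distance at
least $2k$ from columns $0$ and $2k+1$. After fewer than $2k$ rounds, the joint
distribution of $(y_0,y_{2k+1})$ is the same for both values of $\sigma$. For
one of these values, the algorithm succeeds with probability at most $1/2$.
\qed

\section{Details of the Applications}\label{app:apps}

We use the following published solvers.
\begin{itemize}
\item \emph{Box-simplex games}~\cite{She,CST,JT}. If $G$ has size $N$ and rows
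of $\ell_1$ norm at most $1$, then $\max_i(Gx-h)_i$ can be minimized over
$[0,1]^n$ to additive error $\eps$ in $\tO(N/\eps)$ time.
\item \emph{Packing LPs}~\cite{AO}. A feasible solution of value at least
$(1-\eps)\OPT$ can be found with constant probability in $\tO(N/\eps)$ time.
Repetition amplifies the probability.
\item \emph{Mixed packing and covering}~\cite{MRWZ}. Let $G,G'\ge0$ have total
size $N$. In $\tO(N/\eps^3)$ work and $\tO(1/\eps^3)$ depth, one can either
find $x\ge0$ with $Gx\le(1+\eps)\one$ and $G'x\ge\one$, or correctly report
that no $x\ge0$ satisfies $Gx\le\one$ and $G'x\ge\one$.
\end{itemize}

\subsection{Proof of Theorem~\ref{th:solve}}

\paragraph*{Box-Constrained LPs.}
Let
\[
V(t)=\min\{c^Tx:x\in[0,1]^n,\ \|Ax-b\|_\infty\le t\}.
\]
This function is convex and nonincreasing, and $V(0)=\OPT$. For a guess
$\lambda\in[-1,1]$, minimize
\[
\max\big(c^Tx-\lambda,\ \|Ax-b\|_\infty-\eps/2\big)
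\]
over the cube to additive error $\eps/8$. Accept $\lambda$ if the value found
is at most $\eps/8$. Every $\lambda\ge V(\eps/2)$ is accepted, so bisection
finds an accepted $\lambda\le V(\eps/2)+\eps/8$. The corresponding point
satisfies
\[
\|Ax-b\|_\infty\le5\eps/8,\qquad c^Tx\le V(\eps/2)+\eps/4 .
\]

Apply Algorithm~\ref{alg:cross} to $x$ with accuracy $\eps/4$. By
Corollary~\ref{co:main}(a), the output always satisfies
$\|Ay-b\|_\infty\le\eps$. Put $\gamma=V(0)-V(\eps/2)\ge0$. Convexity gives
$V(\eps)\ge V(0)-2\gamma$. Hence the random variable
\[
Y=c^Ty-V(0)+2\gamma
\]
is nonnegative. Since $\E y=x$, we have $\E Y\le\gamma+\eps/4$. By Markov's
inequality, $Y\le2\gamma+\eps/2$ with probability at least $1/2$, and in that
case $c^Ty\le\OPT+\eps/2$.

Repeat the crossover $O(\log(1/\delta))$ times from the same $x$, with total
failure probability $\delta/2$, and keep the output of least cost.

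\paragraph*{Packing LPs.}
Let $\alpha=\eps/4$, and find a feasible $x$ with $c^Tx\ge(1-\alpha)\OPT$.
Apply Algorithm~\ref{alg:cross}, with accuracy $\alpha/2$ and no upper bounds,
to the nonnegative matrix $[A\ \ I]$ and the point $(x,\one-Ax)$. Divide the
output by $1+\alpha$ and call the result $(y,s)$.

By Corollary~\ref{co:main}(b), the vector $b'=Ay+s$ satisfies
$(1-2\alpha)\one\le b'\le\one$. So $y$ is always feasible. When $(y,s)$ is
basic, $y$ is a vertex of $\{x\ge0:Ax\le b'\}$. The deficit $\OPT-c^Ty$ is
nonnegative and has expectation at most $2\alpha\OPT$. It is therefore at most
$\eps\OPT$ with probability at least $1/2$. Repeat as before, and keep the
output of greatest value. \qed

\subsection{Proof of Theorem~\ref{th:round}}

We may assume $\Delta>0$. Let $p$ be the number of blocks, and put
\[
H=\lceil2\eps^{-1}\ln(2n)\rceil,\qquad\alpha=\eps/(6H).
\]
Start with $y=x$ and with all rows of $A$ \emph{active}. Perform $H$ rounds of
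the following steps.
\begin{enumerate}
\item Permanently deactivate every row $i$ with
$\sum_{j\in\supp y}A_{ij}(1-y_j)\le(1+\eps)\Delta$.
\item Form the matrix consisting of the active rows and the indicator rows of
the $p$ blocks. Apply Algorithm~\ref{alg:cross} to this matrix and $y$, with no
upper bounds, accuracy $\alpha/2$ and failure probability $\delta/H$.
\item Rescale each block of the result to have sum $1$, and call this point
$y$.
\end{enumerate}
At the end, choose one variable from each block according to $y$. Let $X$ be
the indicator vector of the chosen variables.

By Corollary~\ref{co:main}(b), step 2 changes each block sum and the value of
each active row by a factor in $[1-\alpha,1+\alpha]$. So a round multiplies
$\E y$ by at most $1/(1-\alpha)$, and multiplies the value of an active row by
at most $(1+\alpha)/(1-\alpha)$. Both factors are at most $e^{3\alpha}$, and
$e^{3\alpha H}=e^{\eps/2}\le1+\eps$. Hence $\E X\le(1+\eps)x$, and
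$(Ay)_i\le(1+\eps)(Ax)_i$ for as long as row $i$ is active.

Consider the nonnegative integer
\[
\phi=|\supp y|-p=\sum_{j\in\supp y}(1-y_j).
\]
The quantities tested in step 1 sum to at most $\Delta\phi$ over all rows. So
at most $\phi/(1+\eps)$ rows remain active. If step 2 returns a basic point,
its support has size at most $p+\phi/(1+\eps)$. Thus $\phi$ falls by a factor
of at least $1+\eps$.

With probability at least $1-\delta$ this happens in every round. Since
$(1+\eps)^H\ge2n$, we then end with $\phi=0$. In that case $y$ is integral and
$X=y$.

A row that is still active satisfies the claimed bound. Suppose that row $i$
was deactivated at the point $y'$. Supports never grow, so
\[
(AX)_i\le\sum_{j\in\supp y'}A_{ij}\le(Ay')_i+(1+\eps)\Delta
\le(1+\eps)\big((Ax)_i+\Delta\big).
\]
This proves Theorem~\ref{th:round}. \qed

\subsection{Proof of Corollary~\ref{co:vec}}

Let $\tau_0=\max_j\min_i\max_\ell p_{ij\ell}$. Then $\tau_0\le\OPT\le N\tau_0$,
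and the case $\tau_0=0$ is trivial. For a guess $\tau$, discard the pairs
$(i,j)$ with $\max_\ell p_{ij\ell}>\tau$. Apply the mixed packing and covering
solver to
\[
\sum_ix_{ij}\ge1\ \text{ for all }j,\qquad
\sum_jp_{ij\ell}x_{ij}\le\tau\ \text{ for all }i,\ell .
\]
It returns a solution for every $\tau\ge\OPT$. Bisection therefore finds
$\tau\le(1+\eps)\OPT$ and a solution with loads at most $(1+\eps)\tau$. Scale
the variables of each job down so that they sum to $1$.

The load matrix has column sums at most $d\tau$. Theorem~\ref{th:round}, with
one block for each job, gives a schedule with loads at most
\[
(1+\eps)(1+\eps+d)\tau\le(1+\eps)^3(d+1)\OPT .
\]
Replacing $\eps$ by $\eps/7$ completes the proof. \qed

\section{Finite Precision}\label{app:bits}

Suppose that the entries of $A$ and $x$, and the finite entries of $u$, are
dyadic rationals with at most $\beta$ bits. We describe the variant of
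Algorithm~\ref{alg:cross} and check that the proofs still apply.

\paragraph*{Parameters.}
Round each nonzero row normalizer $(|A|D)_i$ up to a power of two. This at most
doubles the error of a phase, so take $\eta$ to be the largest power of two not
exceeding $\eps/(2P)$. Take $T$ to be the least power of two that is at least
$40R\ln(8m)/\eta$. Let $\gamma=c_0/T$, where $c_0<1$ is a sufficiently small
absolute constant and a power of two.

\paragraph*{The Tracker.}
The tracker now receives $f$ only to within $\gamma$. It performs two extra
inner iterations. It stores $r$, $\ln q$ and the iterates $w^l$ to within
$\gamma$, with $q$ dyadic, and it updates $p$ exactly.

For the analysis, define $w=W(q)$ and $r^+$ by \eqref{eq:state} exactly, from
the last stored $q$. Each inner iteration is a contraction by $1/2$ followed by
an error of $O(\gamma)$. Hence \eqref{eq:rstep} holds, for the exact $f$, with
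\[
\|\theta\|_\infty\le\frac1{16T}+O(\gamma)\le\frac1{4T}.
\]
The potential argument in Appendix~\ref{app:track} uses only $w=W(q)$,
\eqref{eq:state} and \eqref{eq:rstep}, so it is unchanged. Returning $w$ to
within $\gamma$ adds at most $1$ to the bound of Lemma~\ref{lem:track}, and the
larger $T$ absorbs this.

The rows of $\bar M$ come in opposite pairs. So \eqref{eq:rstep} and the upper
bound on $r$ also give $r_i\ge-\ln(8m)-1/2$. Thus $O(\Lambda)$ bits suffice for
the stored values of $q$, $r$ and $w$.

\paragraph*{Random Thresholds.}
Let $\xi$ be the largest power of two with
\[
RT(m+n)(2^R+1)\,\xi/\gamma\le1/25 .
\]
In each step of Algorithm~\ref{alg:expand}, draw fresh independent $\zeta$ and
$\zeta'$ uniformly from the multiples of $\xi$ in $[0,\gamma)$. Send the
tracker the vector $\gamma\lfloor(M_Sg+\zeta\one)/\gamma\rfloor$ in place of
$M_Sg$. Remove $j$ from $S$ when $|v_j|\ge1-\zeta'$, and for such $j$ output
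$d_j=\operatorname{sign}(v_j)$. We still have $\|d-v\|_\infty\le2/T$, so
$\|Md\|_\infty\le\eta$ holds for every starting point in $C$.

Fix all values of $\zeta$ and $\zeta'$. The input to the tracker still depends
on $g$ only through $M_Sg$, and $|v_j|<1$ still holds on $S$. The comparison of
two runs in Appendix~\ref{app:cross} therefore applies without change. For a
uniform real starting point, the nullity fails to halve with probability at
most $e/6$.

\paragraph*{A Discrete Starting Point.}
The algorithm actually starts from a uniform real point rounded down to
multiples of $\xi$. This can be sampled with $O(\Lambda)$ bits per coordinate.
Couple the real and rounded runs by using the same values of $\zeta$ and
$\zeta'$.

As long as their messages and sets $S$ agree, the two runs receive the same
corrections. Their iterates then differ by at most $2^R\xi$ in the maximum
norm. Each of the at most $m+n$ roundings and threshold tests in the next step
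disagrees with probability at most $(2^R+1)\xi/\gamma$. By the choice of $\xi$,
the two final sets $S$ coincide with probability at least $24/25$. Since
$e/6+1/25<1/2$, the proof of Lemma~\ref{lem:phase} goes through, and so does
that of Theorem~\ref{th:main}.

Each stage adds $O(\Lambda)$ bits to the entries of $v$, so each phase adds
$O(\Lambda^2)$ bits to the entries of $y$. All stored numbers therefore have
$O(\beta+\Lambda^3)$ bits.

\end{document}
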